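\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ad}{ad}

\title{Quasisymmetric maps of boundaries of amenable hyperbolic groups of connected type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Dymarz proved that quasisymmetric maps of $N\times\Q_m$ are bilipschitz when $N$ is a Carnot group and $m\ge2$. We remove the factor $\Q_m$ for several classes of Carnot groups. They include all free nilpotent groups and all nilradicals of parabolic subalgebras of split simple Lie algebras, apart from the abelian and Heisenberg groups, for which the statement is false. No smoothness is assumed. This gives new cases of Xie's rigidity conjecture and of the pointed sphere conjecture. We do not settle these conjectures in general.
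\end{abstract}

\section{Introduction}
A quasisymmetric map controls ratios of distances, and in general it need not control the distances themselves. Dymarz \cite{Dym} found that it does control them on $N\times\Q_m$, where $N$ is a Carnot group and $m\ge2$. Her proof uses the branching of the $(m+1)$-valent tree, so it does not reach the endpoint $m=1$, where $\Q_1$ is a point. There the statement fails for $\R^n$ and for the Heisenberg groups \cite{Bal}. Xie conjectured that these are the only exceptions (see \cite{KMX1}).

Write $\fn=V_1\oplus\dots\oplus V_s$ for the Lie algebra of $N$. Let $A$ be its group of graded automorphisms and $\fa$ the Lie algebra of $A$. Call $N$ \emph{split irreducible} if $\fa$ acts absolutely irreducibly on $V_1$ and the semisimple algebra $[\fa,\fa]$ is split. By the \emph{relations} of $N$ we mean a minimal homogeneous set of defining relations for $\fn$, as a quotient of the free Lie algebra on $V_1$.

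\begin{thm}\label{main}
Let $N$ be a Carnot group which is neither abelian nor a Heisenberg group. Suppose that one of the following holds.
\begin{itemize}
\item[(a)] $N$ is free nilpotent, of any rank and step.
\item[(b)] $\fn$ is the nilradical of a parabolic subalgebra of a split real simple Lie algebra.
\item[(c)] $N$ is split irreducible, and either $N$ has step two or all its relations have the same degree.
\end{itemize}
Then for every $m\ge1$, all quasisymmetric maps of $N\times\Q_m$ onto itself are bilipschitz.
\end{thm}

Only $m=1$ needs proof. In that case $N\cup\{\infty\}$ is the boundary of the negatively curved homogeneous space $G=N\rtimes\R$, where $\R$ acts by dilations. It is asked in \cite[\S3.4]{Dym} whether, away from the symmetric spaces, the quasi-isometries of such spaces respect height. The pointed sphere conjecture \cite{Cor} predicts that they fix $\infty$.

\begin{cor}\label{QI}
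Let $N$ be as in Theorem \ref{main}, with the parabolic subalgebra maximal in case (b). Then every quasi-isometry of $G$ fixes $\infty$ and is height-respecting.
\end{cor}

One group, the free nilpotent group of rank two and step three (the \emph{Cartan group}), needs an argument of its own. All other cases come from two criteria which can be tested on any Carnot group.

\begin{thm}\label{criteria}
Let $N$ be a nonabelian Carnot group satisfying one of the following.
\begin{itemize}
\item[(I)] The top weight part of $H^2(\fn_\C)$ has an $A$-invariant subspace $W\ne0$ such that the restriction $W\to H^2(\fk)$ is injective for every ideal $\fk\subset\fn_\C$ of codimension one.
\item[(II)] Some $a\in\fa$ is diagonalizable over $\R$, and its kernel $\fn_0$ satisfies $\fn_0\cap V_1\neq0$ and $\fn_0\cap V_s\not\subset[\fn_0,\fn_0]$.
\end{itemize}
Then all quasisymmetric maps of $N$ onto itself are bilipschitz. If $A$ acts irreducibly on $V_1$, the conclusion of Corollary \ref{QI} holds as well.
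\end{thm}

Condition (I) can fail only for a very specific reason. The Serre relations in the next statement are defined in Section \ref{serreSEC}.

\begin{thm}\label{serre}
Suppose that $N$ is nonabelian, that $\fa$ acts absolutely irreducibly on $V_1$, and that (I) fails. Then every relation of top degree follows from the Serre relations and the relations of lower degree. If all relations have the same degree, then $\fn_\C$ is the nilradical of a maximal parabolic subalgebra of a complex simple Lie algebra.
\end{thm}

These results should be set beside the known cases of Xie's conjecture. Le Donne and Xie \cite{LX} proved it when $A$ acts reducibly on $V_1$; their method also reproves the Carnot case of \cite{Dym}. Kleiner, M\"uller and Xie \cite{KMX2} proved it when the local smooth contact maps of $N$ form an infinite dimensional family. For the other groups, smooth global quasiconformal maps are affine \cite{CO}, and the difficulty is the lack of smoothness. This has been overcome when $A$ acts conformally on $V_1$ \cite{Pan,CC}, for products \cite{KMX1}, and for the group of unipotent upper triangular matrices \cite{KMX3}. For homogeneous spaces that are not of Carnot type, see \cite{CP}. None of these results applies to the free nilpotent groups of Theorem \ref{main}, for which $A=GL(V_1)$. As far as we know, case (a) is new for every rank and step that it covers.

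Our analytic input is the pullback theorem of \cite{KMX1}. The idea of conjugating translations by a contact map comes from the regularity theorems of Ottazzi--Warhurst \cite{OW}, Lelmi \cite{Lel} and Austin \cite{Aus}, which assume at least Euclidean Lipschitz regularity. Lemma \ref{finite} is in the spirit of the rank one criterion of \cite{OW}. The passage from nilpotent to Kac--Moody algebras goes back to Santharoubane \cite{San}.\\

\noindent{\bf Remark.} The statement one would like is Theorem \ref{main} without (a)--(c), and we fall short of it. Theorem \ref{criteria} leaves open some groups of each of the following kinds:
\begin{itemize}
\item groups for which $V_1$ is irreducible under $A$ but not absolutely irreducible under $\fa$;
\item groups with Serre relations in top degree and other relations in lower degree;
\item nilradicals in non-split real forms.
\end{itemize}
We also do not prove that quasisymmetric maps are smooth.

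\subsection{Outline}
Section \ref{prelimSEC} reduces the problem to a bound on the Pansu differential. Section \ref{relSEC} treats condition (I) and proves Theorem \ref{serre}. Section \ref{flowSEC} treats condition (II). Theorem \ref{main} and Corollary \ref{QI} are proved in Section \ref{proofSEC}. The appendix handles the Cartan group.

\section{Preliminaries}\label{prelimSEC}
Throughout, $N$ is nonabelian and carries a Carnot--Carath\'eodory metric and Haar measure. We write $n=\dim N$, $\nu=\sum j\dim V_j$, and $\delta_r$ for the dilations. For $h\in A$, $|h|$ is the operator norm on $V_1$.

\subsection{Admissible maps}
A homeomorphism $f$ is \emph{quasisymmetric} if, for some homeomorphism $\eta$ of $[0,\infty)$ and all distinct $x,y,z$,
$$\frac{d(f(x),f(y))}{d(f(x),f(z))}\le\eta\Big(\frac{d(x,y)}{d(x,z)}\Big).$$
A quasi-isometry of $G$ is \emph{height-respecting} if it changes the $\R$-coordinate by a constant, up to bounded error. A quasi-isometry fixing $\infty$ induces a quasisymmetric map of $N$, and it is height-respecting exactly when that map is bilipschitz (see \cite[\S3.4]{Dym}). A quasi-isometry moving $\infty$ induces a quasiconformal homeomorphism $f:N\setminus\{o\}\to N\setminus\{o'\}$ with $f(x)\to\infty$ as $x\to o$.

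\begin{defn}
A map $f:U\to U'$ is \emph{admissible} if it is a quasisymmetric map of $N$ onto itself, or a map of punctured groups as just described. We say that $N$ has \emph{property (B)} if the Pansu differential $Df$ of every admissible map is essentially bounded.
\end{defn}

Admissible maps are quasiconformal. We use the following standard facts about quasiconformal maps of connected open sets (\cite{Pan,HK}; see also \cite[Theorem 2.12]{KMX1}).
\begin{itemize}
\item They lie in $W^{1,p}_{loc}$ for some $p>\nu$, and so are locally H\"older.
\item They are Pansu differentiable almost everywhere, with $Df\in A$ and $|Df|\,|Df^{-1}|\le K$.
\item The determinant of $Df$ on $\fn$ has constant sign, and its absolute value is the Jacobian in the change of variables formula.
\item Inverses and compositions are quasiconformal, and the chain rule holds.
\end{itemize}
The elements $\delta_{1/|Df|}Df$ stay in a compact subset of $A$. So in any finite dimensional representation of $A$ in which $\delta_r$ acts by $r^w$,
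\begin{equation}\label{norm}
C^{-1}|Df|^w|v|\le|Df\cdot v|\le C|Df|^w|v|.
\end{equation}

\begin{lemma}\label{reduce}
If $f$ is admissible and $|Df|$ is essentially bounded on bounded sets, then $U=N$. If $N$ has property (B), then its quasisymmetric maps are bilipschitz, and all quasi-isometries of $G$ fix $\infty$ and are height-respecting.
\end{lemma}
\begin{proof}
The image of a punctured ball around $o$ would have infinite volume, which gives the first claim. Now let $f$ be quasisymmetric with $|Df|$ bounded. The image of $B(x,d(x,y))$ contains a ball of radius $d(f(x),f(y))/\eta(1)$, and it has volume at most $Cd(x,y)^\nu$. So $f$ is Lipschitz. The same applies to $f^{-1}$.
\end{proof}

\subsection{Pansu pullback}
Give $V_j^*$ weight $j$, and extend weights additively to $\Lambda\fn^*$. Expand a differential form in left invariant forms, and let $\wt$ be the smallest weight that occurs, with $\wt0=\infty$. The Pansu pullback is $f^*\omega(x)=Df(x)^*\omega(f(x))$.

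\begin{thm}[Theorem 4.2 in \cite{KMX1}]\label{pullback}
Let $f:U\to U'$ be in $W^{1,p}_{loc}$ with $p>\nu$. Let $\omega\in\Omega^k(U')$ and $\eta\in\Omega_c^{n-k-1}(U)$ be smooth, with $\wt\omega+\wt d\eta\ge\nu$ and $\wt d\omega+\wt\eta\ge\nu$. Then
$$\int f^*d\omega\wedge\eta+(-1)^k\int f^*\omega\wedge d\eta=0.$$
\end{thm}

The exterior derivative is the sum of the Lie algebra differential $d_0$, which preserves weight, and terms that raise weight. Test forms will come from the following device of Rumin \cite{Rum}.

\begin{lemma}\label{correct}
Suppose that $H^{j+1}(\fn)$ vanishes in weights less than $w$. There is a left invariant differential operator $\eta\mapsto\eta'$ on $j$-forms, commuting with dilations, such that $\wt d\eta'\ge w$ and $\wt(\eta'-\eta)\ge\wt d\eta$. Moreover $\eta'=\eta$ whenever $\wt d\eta\ge w$.
\end{lemma}
\begin{proof}
Choose a weight preserving linear map $\sigma$ such that $d_0\sigma$ is the identity on $d_0$-exact forms. For $i=0,\dots,w-1$ in turn, replace $\eta$ by $\eta-\sigma(d\eta)_i$, where the subscript denotes the weight $i$ part. At stage $i$ we have $\wt d\eta\ge i$. So $(d\eta)_i$ is pointwise $d_0$-closed, hence $d_0$-exact, and the replacement removes it.
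\end{proof}

Finally, a left invariant decomposable form whose kernel is a subalgebra $\mathfrak b$ is closed, since it comes from an invariant volume form on $N/\exp\mathfrak b$.

\section{Relations of top degree}\label{relSEC}
Let $\ell$ be the largest weight in $H^2(\fn)$, which is the largest degree of a relation. Fix an $A$-invariant subspace $W$ of the weight $\ell$ part of $H^2(\fn_\C)$.

\subsection{A linear system}
For a locally integrable function $F:U\to W$, consider the condition
\begin{equation}\label{weak}
\int F\wedge d\eta=0\quad\text{for all }\eta\in\Omega^{n-3}_c(U)\text{ with }\wt d\eta\ge\nu-\ell.
\end{equation}
Only the weight $\nu-\ell$ part of $d\eta$ contributes. That part is pointwise $d_0$-closed, so its pairing with a cohomology class makes sense. By Theorem \ref{pullback}, the function $F=Df^*\alpha$ satisfies \eqref{weak} for every admissible $f$ and every $\alpha\in W$.

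By Poincar\'e duality, $H^{n-2}(\fn)$ vanishes in weights less than $\nu-\ell$. By Lemma \ref{correct}, \eqref{weak} therefore says that $\int F\wedge d\eta'=0$ for all test forms $\eta$. After integration by parts this is a finite system $\mathcal QF=0$ of homogeneous left invariant differential equations. Let $\mathcal U$ be the enveloping algebra of $\fn_\C$, and let $M$ be the quotient of the left $\mathcal U$-module $\mathcal U\otimes W^*$ by the rows of $\mathcal Q$. It is graded and finitely generated.

We view a complex covector $\xi$ on $V_1$ also as a left invariant $1$-form, and as a homomorphism $N\to\C$. The ideals of codimension one in $\fn_\C$ are the kernels of the covectors $\xi\neq0$.

\begin{lemma}\label{exp}
Let $\xi\ne0$, $\fk=\ker\xi$ and $\alpha\in W$. Then $\mathcal Q(e^\xi\alpha)=0$ if and only if $\alpha$ restricts to zero in $H^2(\fk)$.
\end{lemma}
\begin{proof}
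If the restriction is zero, represent $\alpha$ by a closed form of weight $\ell$ that vanishes on $\fk$. Then $\xi\wedge\alpha=0$. So $e^\xi\alpha$ is closed, and it satisfies \eqref{weak}.

Suppose that the restriction is not zero. Poincar\'e duality in $\fk$ gives a closed $(n-3)$-form $\gamma_0$ on $\fk$, of weight $\nu-1-\ell$, with $\alpha\wedge\gamma_0\ne0$ on $\fk$. Put $\gamma=\xi\wedge\gamma_0$. Then $\alpha\wedge\gamma\neq0$ and $(d_0-\xi\wedge)\gamma=0$.

The differential $d_0-\xi\wedge$ is acyclic \cite{Dix}. Indeed, if $\xi(X)=1$, its anticommutator with $i_X$ is $\mathcal L_X-1$, which is invertible because $\mathcal L_X$ is nilpotent. Hence $e^{-\xi}\gamma=d\eta$, where $\eta=e^{-\xi}\beta$ with $\beta$ left invariant. This form satisfies $\eta'=\eta$.

A left invariant operator acts on $e^\xi$ by the same scalar as its formal adjoint acts on $e^{-\xi}$. It follows that $\beta$ pairs with $\mathcal Q(e^\xi\alpha)$ to give $e^\xi\alpha\wedge\gamma\ne0$.
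\end{proof}

The fiber at $\xi$ of the $S(V_1\otimes\C)$-module $M/[\fn,\fn]M$ is dual to the space of solutions $e^\xi\alpha$. So the set $\mathcal C$ of those $\xi\neq0$ for which $W\to H^2(\ker\xi)$ is not injective is the support of this module, less the origin. In particular $\mathcal C$ defines a \emph{closed} subvariety of projective space.

\begin{lemma}\label{finite}
If $\mathcal C$ is empty, then every solution of \eqref{weak} on a connected open set is a polynomial.
\end{lemma}
\begin{proof}
By the Nullstellensatz, $M/[\fn,\fn]M$ is finite dimensional. We deduce that $M$ is finite dimensional. Restore the elements of a homogeneous basis of $[\fn,\fn]$ one at a time, in order of increasing degree. It is then enough to treat the case where $M/ZM$ is finite dimensional, for a homogeneous central element $Z\in[\fn,\fn]$.

In this case $M$ is finitely generated over $\C[Z]$. On the finite dimensional representation $M/(Z-1)M$, the element $Z$ acts as the identity. It also has trace zero, being a sum of commutators. So this representation is zero. Thus $M$ has rank zero over $\C[Z]$, and is finite dimensional.

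It follows that all homogeneous left invariant operators of large degree kill $F$. A coordinate derivative of large order is a combination of such operators with polynomial coefficients \cite[Chapter 1]{FS}. Hence $F$ is a polynomial.
\end{proof}

\begin{prop}\label{propI}
Condition (I) implies property (B).
\end{prop}
\begin{proof}
Let $f$ be admissible. By Lemma \ref{finite}, $P(x)=Df(x)^*|_W$ is a matrix of polynomials. By \eqref{norm}, $|P|$ is comparable to $|Df|^\ell$. So $U=N$ by Lemma \ref{reduce}, and we may assume that $f(1)=1$.

Let $P'$ be the corresponding matrix for $f^{-1}$. By continuity, $P'(f(x))=P(x)^{-1}$ and $|P(x)|\,|P'(f(x))|\le C$ for all $x$.

Given $R>0$, let $B(1,R')$ be the largest ball centered at $1$ inside $f(B(1,R))$. The polynomials of bounded degree form a finite dimensional space, invariant under translations and dilations. So $B(1,R')$ contains a ball of radius $\epsilon R'$ on which $|P'|\ge|P'(1)|/2$. By quasisymmetry, the preimage of that ball contains a ball of radius $\epsilon'R$ inside $B(1,R)$. There $|P|\le C'$. Finite dimensionality now gives $|P|\le C''$ on $B(1,R)$. None of these constants depends on $R$.
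\end{proof}

\subsection{Serre relations}\label{serreSEC}
Assume that $\fa$ acts absolutely irreducibly on $V_1$. Then $\fa_\C=\C\oplus\fl$ with $\fl$ semisimple. Choose Chevalley generators $e_i,f_i,h_i$ for $\fl$, with simple roots $\alpha_i$. Let $\fu$ be the subalgebra generated by the $e_i$. Let $X$ be a lowest weight vector of $V=V_1\otimes\C$, and $\mu$ its weight.

Write $\fn_\C=L/\fr$, where $L$ is the free Lie algebra on $V$. Let $k_i\ge0$ be the least integer such that
$$\sigma_i=(\ad X)^{k_i}(e_iX)\in\fr.$$
The \emph{Serre relations} are the elements of the smallest $\fl$-invariant ideal $\fr'$ containing the $\sigma_i$. This ideal is $A$-invariant. Indeed, after composition with an element of the connected group of $\fl$, any $h\in A$ preserves our Cartan and Borel subalgebras. It then permutes the $\sigma_i$ up to scalars.

\begin{proof}[Proof of Theorem \ref{serre}]
By Hopf's formula, $H^2(\fn_\C)=(\fr/[V,\fr])^*$. We first check that $k_i+1\le\ell$ for all $i$. Suppose that $e_iX\ne0$. The weight $j\mu+\alpha_i$ subspace of $L_j$ is spanned by $(\ad X)^{j-1}(e_iX)$, and the weight $j\mu$ subspace is zero for $j\ge2$. By minimality of $k_i$ we get $\sigma_i\notin[V,\fr]$. So its degree $k_i+1$ is at most $\ell$.

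Let $W$ be the space of functionals on $\fr_\ell$ that vanish on $\fr'+[V,\fr]$. The first assertion says that $W=0$. Since (I) fails, it is enough to show that the set $\mathcal C$ attached to $W$ is empty. This set is closed in projective space and invariant under the group of $\fl$. If it is nonempty, Borel's fixed point theorem shows that it contains the highest weight covector $\xi$. Here $\xi(X)=1$, and $\xi$ vanishes on all other weight spaces.

Let $\tilde\fk\subset L$ be the preimage of $\fk=\ker\xi$, and put $V'=V\cap\fk$. The quotient $\tilde\fk/[\tilde\fk,\tilde\fk]$ is spanned by the spaces $(\ad X)^jV'$. On this quotient $\fu$ commutes with $\ad X$, because $[e,\ad X]=\ad(eX)$ and $eX\in\tilde\fk$ for $e\in\fu$. The $\fu$-module $V'$ is generated by the vectors $e_iX$, and $(\ad X)^{\ell-1}(e_iX)\in\fr'$. Therefore $L_\ell\subset\fr'+[\tilde\fk,\tilde\fk]$, and so
$$\fr_\ell\subset\fr'+(\fr\cap[\tilde\fk,\tilde\fk]).$$
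By Hopf's formula for $\fk$, a class that restricts to zero on $\fk$ vanishes on $\fr\cap[\tilde\fk,\tilde\fk]$. If it lies in $W$, it is then zero. Thus $\xi\notin\mathcal C$, and $\mathcal C$ is empty.

Now suppose that all relations have the same degree. Then $\fr=\fr'$. Extend the Cartan matrix of $\fl$ by an index $0$, setting
$$a_{00}=2,\qquad a_{i0}=\mu(h_i),\qquad a_{0i}=-k_i.$$
This is a generalized Cartan matrix. It is indecomposable because $\fl$ acts faithfully on $V$. Let $\fs$ be its Kac--Moody algebra \cite{Kac}, graded by the coefficient of $\alpha_0$.

The $\fl$-module $\fs_1$ is integrable and generated by the lowest weight vector $e_0$, so it is isomorphic to $V$. It generates $\fs_{>0}$, and the $\sigma_i$ vanish there. Hence $\fs_{>0}$ is a quotient of $L/\fr'=\fn_\C$. So $\fs$ is finite dimensional, and therefore simple. By Serre's presentation, $\fu\ltimes\fs_{>0}$ in turn maps onto $\fu\ltimes\fn_\C$. Comparing dimensions gives $\fn_\C\cong\fs_{>0}$.
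\end{proof}

\noindent{\bf Remark.} If $N$ is split irreducible, then $e_i,f_i,h_i$ and $X$ can be taken real. The last isomorphism then identifies $\fn$ with a nilradical in the split form of $\fs$.

\section{Central flows}\label{flowSEC}
Let $f:U\to U'$ be admissible and let $Z\in V_s$. Put
$$\phi_t(y)=f\big(f^{-1}(y)\exp tZ\big),\qquad u(y)=Df(f^{-1}(y))Z.$$
Since $Z$ is central, $\phi_t$ is conjugate to a left translation. So these maps are uniformly quasiconformal. They are defined on any given compact subset of $U'$ once $t$ is small. Pansu differentiability gives
\begin{equation}\label{speed}
\delta_{t^{-1/s}}\big(y^{-1}\phi_t(y)\big)\to\exp u(y)\quad\text{for almost every }y,\text{ as }t\downarrow0.
\end{equation}
Since $D\phi_t(f(x))=Df(x\exp tZ)Df(x)^{-1}$, we have $D\phi_t\to I$ locally in measure. Also $D\phi_t$ is bounded in $L^\nu_{loc}$, because $|D\phi_t|^\nu$ is comparable to the Jacobian.

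We do not know in advance that $u$ is locally integrable. For this reason we work with bounded functions of $u$.

\begin{lemma}\label{lines}
Suppose that $A$ acts irreducibly on $V_1$. Let $X\in V_1$ and $\zeta\in V_s^*$ be nonzero. Assume that $X(\arctan\zeta(u))=0$ as a distribution on $U'$, for all admissible $f$ and all $Z\in V_s$. Then $N$ has property (B).
\end{lemma}
\begin{proof}
For each $\tau\in\R$, the covector $\zeta\circ Df(f^{-1}(y))|_{V_s}$ takes the same value at $y$ and at $y\exp\tau X$, for almost every $y$. The puncture lies on only one line and plays no role. Put $\lambda(y)=|Df(f^{-1}(y))|$. By \eqref{norm},
$$\lambda(y\exp\tau X)\le C\lambda(y)\quad\text{almost everywhere},$$
with $C$ independent of $\tau$. Applying this to $h\circ f$ with $h\in A$, we get such an inequality for each vector in the orbit of $X$. This orbit contains a basis $X_1,\dots,X_r$ of $V_1$.

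By Chow's theorem and dilation, every $g\in N$ is a product of a bounded number of elements of the groups $\exp\R X_j$. So $\lambda(yg)\le C'\lambda(y)$ for every $g$ and almost every $y$. By Fubini's theorem, $\lambda$ is essentially bounded.
\end{proof}

\begin{prop}\label{propII}
If (II) holds and $A$ acts irreducibly on $V_1$, then $N$ has property (B).
\end{prop}
\begin{proof}
Split $\fn=\fn_+\oplus\fn_0\oplus\fn_-$ according to the sign of the eigenvalues of $a$. The summands are graded subalgebras. Choose $0\ne X\in\fn_0\cap V_1$. Choose a covector $\zeta\ne0$ of weight $s$ that vanishes on $\fn_+$, $\fn_-$ and $[\fn_0,\fn_0]$. Let $P$ and $H$ be the connected subgroups with Lie algebras
$$\mathfrak p=\fn_+\oplus\R X,\qquad\mathfrak h=\fn_-\oplus(\fn_0\cap\ker\zeta).$$
Multiplication $N_+\times N_0\times N_-\to N$ is a diffeomorphism. Define $\theta(g_+g_0g_-)=\zeta(\log g_0)$. This function is left $P$-invariant, right $H$-invariant, and homogeneous of degree $s$. It agrees with $\zeta$ on $\exp V_s$.

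Let $\omega$ and $\beta$ be left invariant decomposable forms with kernels $\fn_0\oplus\fn_-$ and $\mathfrak p$. Both are closed, and their degrees add up to $n-1$. If $\omega$ has weight $w$, then $\beta$ has weight $\nu-w-1$. The form $\omega\wedge\beta$ has kernel $\R X$.

Let $\chi$ and $\kappa$ be smooth functions on $N/P$ and $N/H$, and let $\psi\in C_c^\infty(U')$. Then $d\chi\wedge\beta=0$. Also $d(\kappa\omega)$ is a multiple of $\zeta\wedge\omega$, which has weight $w+s$. Apply Theorem \ref{pullback} to $\phi_t$, with the forms $\kappa\omega$ and $\psi\chi\beta$. The term containing $d(\kappa\omega)$ has weight $\nu+s-1>\nu$, so it vanishes. We obtain
$$\int\chi(y)\,\kappa(\phi_t(y))\;\phi_t^*\omega\wedge d\psi\wedge\beta=0.$$
By the Stone--Weierstrass theorem, the product $\chi\kappa$ may be replaced by any continuous function on $N/P\times N/H$. One such function is $(y,y')\mapsto\arctan(\theta(y^{-1}y')/t)$. Thus
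$$\int\arctan\Big(\frac{\theta(y^{-1}\phi_t(y))}{t}\Big)\;\phi_t^*\omega\wedge d\psi\wedge\beta=0.$$
Let $t\downarrow0$. The first factor is bounded, and by \eqref{speed} it tends to $\arctan\zeta(u)$ almost everywhere. Since $w<\nu$, we have $\phi_t^*\omega\to\omega$ in $L^1_{loc}$. Finally $\omega\wedge d\psi\wedge\beta$ is a fixed nonzero multiple of $(X\psi)\,\mathrm{vol}$. So $X(\arctan\zeta(u))=0$, and Lemma \ref{lines} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criteria}]
If $A$ acts irreducibly on $V_1$, combine Propositions \ref{propI} and \ref{propII} with Lemma \ref{reduce}. Otherwise every quasisymmetric map of $N$ is bilipschitz by \cite[Theorem 1.2]{LX}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofSEC}
By \cite{Dym} we may take $m=1$. By \cite[Theorem 1.2]{LX} we may assume that $A$ acts irreducibly on $V_1$. This is automatic for the groups in Corollary \ref{QI}. So both Theorem \ref{main} and Corollary \ref{QI} follow once we prove property (B). For the Cartan group this is Proposition \ref{cartan}. For every other group we verify (I) or (II).

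\subsection{Nilradicals}
Let $\fs$ be split and simple, with highest root $\tau$. The parabolic subalgebra is given by a set $S$ of simple roots. The degree of a root is the sum of its coefficients on $S$, and $\tau$ has degree $s\ge2$.

Call a root $\alpha$ of degree one \emph{good} if the only roots in the plane spanned by $\alpha$ and $\tau$ are $\pm\alpha,\pm\tau$. If there is a good root, take a generic element $a$ of the split Cartan subalgebra that annihilates this plane. Then $\fn_0=\fs_\alpha\oplus\fs_\tau$ is abelian, and (II) holds.

If no element of $S$ is orthogonal to $\tau$, then $\fn$ is abelian or Heisenberg. So some $\alpha\in S$ is orthogonal to $\tau$. We may assume that no such $\alpha$ is good. Then the roots in the plane of $\alpha$ and $\tau$ form a system of type $B_2$ or $G_2$. In particular $\fs$ is not simply laced, so exactly one simple root $\alpha_c$ is not orthogonal to $\tau$.

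Suppose that $\alpha_c\in S$. Then $V_s=\fs_\tau$. Since $\tau-\alpha$ is not a root, the proper $A$-invariant subspace $\{X\in V_1:[X,V_{s-1}]=0\}$ contains $\fs_\alpha$. This contradicts irreducibility. So every element of $S$ is orthogonal to $\tau$.

If $\fs$ has type $G_2$, then $S$ consists of the short simple root, and $N$ is the Cartan group. Otherwise, for each $\alpha\in S$ the plane has type $B_2$, and $(\tau+\alpha)/2$ is a root. This determines $\alpha$, so $S=\{\alpha\}$ and $s$ is odd. Among the types $B_n$, $C_n$ and $F_4$, an odd coefficient $s\ge3$ occurs only in $F_4$, where
$$\tau=2\alpha_1+3\alpha_2+4\alpha_3+2\alpha_4\quad\text{and}\quad\alpha=\alpha_2.$$
The short root $\alpha_2+\alpha_3$ has degree one and is orthogonal to $\tau$. In $B_2$ no short root is orthogonal to a long one, so this root is good. This proves case (b).

\subsection{Split irreducible groups}
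We may assume that (I) fails. If all relations have the same degree, then Theorem \ref{serre} and the remark after its proof put us in case (b). This also proves (a), since a free nilpotent group has $\fa=\mathfrak{gl}(V_1)$ and has all its relations in degree $s+1$.

There remain the two-step groups with $\ell=3$. We use the notation of Section \ref{serreSEC}, over $\R$. By Theorem \ref{serre}, some $k_i$ equals $2$. So $Z=[X,e_iX]$ is a nonzero vector in $V_2$, of weight $2\mu+\alpha_i$. Let $\mathfrak t\subset\fa$ be spanned by the split Cartan subalgebra of $\fl$ and the grading derivation. We write its weights as pairs (weight for $\fl$, degree).

Suppose that $\fl$ has rank at least two. Since $V_1$ is faithful, it has a weight $\mu'\notin\mu+\R\alpha_i$. Take a generic $a\in\mathfrak t$ that annihilates $(\mu',1)$ and $(2\mu+\alpha_i,2)$. The span of these two weights does not contain $(\mu,1)$, so $X\notin\fn_0$. But any expression of $2\mu+\alpha_i$ as a sum of two weights of $V_1$ involves $\mu$. Hence $Z\notin[\fn_0,\fn_0]$, and (II) holds.

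Suppose that $\fl=\mathfrak{sl}_2$. As $N$ is not Heisenberg, $\dim V_1\ge3$. So $Z$ has negative weight, and $e_1Z\ne0$ has weight $2(\mu+\alpha_1)$. Take $0\neq a\in\mathfrak t$ annihilating $(\mu+\alpha_1,1)$. Then $\fn_0\cap V_1=\R e_1X$, so $\fn_0$ is abelian. It contains $e_1Z$, and again (II) holds. This proves (c).\qed

\appendix
\section{The Cartan group}
Criteria (I) and (II) do not cover this group. We use instead two quantities with a sign. One comes from a class in $H^2(\fn)$. The other is the integral of $x^2\,dy$, familiar from the theory of rigid horizontal curves \cite{BH}.

\begin{prop}\label{cartan}
The Cartan group has property (B).
\end{prop}
\begin{proof}
Choose coordinates $(x,y,z,v,w)$ of degrees $1,1,2,3,3$, in which an orthonormal left invariant horizontal frame is
$$X=\partial_x,\qquad Y=\partial_y+x\partial_z+\tfrac12x^2\partial_v+xy\partial_w.$$
Put $T=[X,Y]$, $Z_1=[X,T]=\partial_v$ and $Z_2=[Y,T]=\partial_w$. Here $\nu=10$ and $A=GL_2(\R)$. An element $h\in A$ has determinant $(\det h)^5$ on $\fn$. We verify the hypothesis of Lemma \ref{lines} for the direction $Y$ and the covector $\zeta=Z_1^*$.

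Fix $f$ and $Z$, and let $\phi$ be either of $\phi_{\pm t}$, with $t>0$ small. Put $h=D\phi|_{V_1}$ and write $hY=bX+cY$. Since $\det Df$ has constant sign, $\det h>0$. Write $\log(p^{-1}\phi(p))=a_1+a_2+a_3$ with $a_j\in V_j$, and set
$$\rho=|a_3|+|a_1||a_2|+|a_1|^3,\qquad I(B)=\sum_{\pm}\int_B\rho,$$
where the sum is over the two choices of $\phi$.

Below, $B\Subset B'$ are concentric balls inside a fixed ball $B_0\Subset U'$. Constants may depend on the balls but not on $t$. We pass through intermediate balls without comment, and $\psi\ge0$ denotes a cutoff function between two of them. By H\"older continuity, $|a_j|\le C\epsilon^j$ on $B_0$, where $\epsilon=t^\gamma$ for some $\gamma>0$.

The displacement of $\phi^{-1}$ at $\phi(p)$ has logarithm $-(a_1+a_2+a_3)$. Also $|h|\le1+C(\det h)^5$. So a change of variables gives
\begin{equation}\label{c0}
\int_B\rho\,(1+|h|)\le CI(B').
\end{equation}

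\emph{Step 1. We claim that}
\begin{equation}\label{c1}
\int_Bb^2\det h\le CI(B').
\end{equation}
The forms $\alpha=X^*\wedge Z_1^*$ and $\beta=X^*\wedge T^*\wedge Z_1^*$ are closed, of weights $4$ and $6$. Since $hZ_2=(\det h)(bZ_1+cZ_2)$, we have $\phi^*\alpha\wedge\beta=b^2\det h\,\mathrm{vol}$ for a suitable volume form.

The space $H^4(\fn)$ is concentrated in weight $9$. So Lemma \ref{correct} gives $\eta=(\psi\beta)'$ with $\wt d\eta\ge9$ and $\wt(\eta-\psi\beta)\ge7$. Let $\omega$ be a primitive of $\alpha$. Theorem \ref{pullback}, applied to $\phi$ and to the identity, gives
$$\int\psi\,b^2\det h\,\mathrm{vol}=\int(\phi^*\omega-\omega)\wedge d\eta.$$

On $N\times N$, the closed form $\mathrm{pr}_2^*\alpha-\mathrm{pr}_1^*\alpha$ restricts to zero on the diagonal. The homotopy $(p,p\exp a)\mapsto(p,p\exp\tau a)$ provides a primitive $\kappa$. It is invariant under diagonal left translations and homogeneous of degree $4$. On horizontal vectors its coefficients are therefore homogeneous polynomials of degree $3$ in $a$.

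Now $\mathrm{pr}_2^*\omega-\mathrm{pr}_1^*\omega=\kappa+dq$ for a smooth function $q$. So on horizontal vectors, $\phi^*\omega-\omega$ is the differential of the Sobolev function $q(p,\phi(p))$, plus a term bounded by $C\rho(1+|h|)$. The form $d\eta$ is closed and sees only the horizontal part of a $1$-form. So the first term integrates to zero, and \eqref{c1} follows from \eqref{c0}.

\emph{Step 2. An almost monotone function.}
For a smooth function $g$ on $N$ and $E\in V_1$, we have
$$E\big[g(p^{-1}\phi(p))\big]=\big((hE)g-\tilde Eg\big)(p^{-1}\phi(p)),$$
where $\tilde E$ is the right invariant field. We have $\tilde Yv=0$. Indeed, left translation by $\exp\tau Y$ preserves $x$, and hence the horizontal derivatives of $v$, while $v(\exp\tau Y)=0$. Also $T\tilde Xv=\tilde Xx=1$, so $\tilde Xv-z$ is a quadratic form in $x,y$.

From now on, $x,y,z,v$ denote the coordinates of $p^{-1}\phi(p)$, as functions of $p$. Then $Yx=b$, $Yy=c-1$ and $Yv=cx^2/2$. So $\vartheta=v-x^2y/2$ satisfies
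\begin{equation}\label{c2}
Y\vartheta=\tfrac12x^2-xyb\ge\tfrac14x^2-y^2b^2,\qquad|\vartheta-\zeta(a_3)|\le C(|a_1||a_2|+|a_1|^3).
\end{equation}
We have $y^4\le C\epsilon\rho$ and $b^4\le Cb^2\det h$. By the Cauchy--Schwarz inequality and \eqref{c1},
\begin{equation}\label{c3}
\int_By^2b^2\le C\epsilon^{1/2}I(B').
\end{equation}
Integrating \eqref{c2} against $\psi$ gives $\int_Bx^2\le CI(B')$. All of this applies equally to any rotation of the frame $X,Y$. Hence $\int_B|a_1|^2\le CI(B')$.

\emph{Step 3. The lower layers.}
The formula in Step 2 also gives
$$|Xv+z|\le C|a_1|^2(1+|h|),\qquad|Xz|\le C|a_1|(1+|h|).$$
Integrate by parts in $\int\psi z\,Xv$. Using $|v|\le C\rho$, $|z||a_1|^2\le C\epsilon\rho$ and \eqref{c0}, we get $\int_Bz^2\le C\epsilon I(B')$. Since $|a_2|\le C(|z|+|a_1|^2)$ and $|a_1|^4\le C\epsilon\rho$, the same bound holds for $\int_B|a_2|^2$. With Step 2 this gives
\begin{equation}\label{c4}
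\int_B\big(|a_1||a_2|+|a_1|^3\big)\le C\epsilon^{1/2}I(B').
\end{equation}

\emph{Step 4. The top layer.}
Let $\tau_0$ be small compared to the gap between $B$ and $B'$. Integrate \eqref{c2} along $Y$-lines, and use \eqref{c3} and \eqref{c4}. For $0<\tau<\tau_0$ and almost every $p\in B$ we obtain
\begin{equation}\label{c5}
\zeta(a_3)(p\exp(-\tau Y))-e_\tau(p)\le\zeta(a_3)(p)\le\zeta(a_3)(p\exp\tau Y)+e_\tau(p).
\end{equation}
Here and below, $e_\tau$ denotes a nonnegative function with $\int_Be_\tau\le C\epsilon^{1/2}I(B')$, uniformly in $\tau$. Using also the frame rotated by $\pi/2$, we find
$$|a_3(p)|\le C\sum_{E=\pm X,\pm Y}|a_3(p\exp\tau E)|+e_\tau(p).$$
Iterate this inequality ten times, alternating between the frame $X,Y$ and its rotation by $\pi/4$. Choose the parameters $\tau=(\tau_1,\dots,\tau_{10})$ independently and uniformly in $(0,\tau_0)$. The result is
$$|a_3(p)|\le C\sum_j|a_3(p\,g_j(\tau))|+e_\tau(p).$$
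Each of the finitely many maps $g_j$ is a product of ten one-parameter groups, any two consecutive ones of which generate $N$. So the dimension of the Zariski closure of the partial products grows at least every second step, until it reaches $5$. Thus $g_j$ is a dominant polynomial map, and the law of $g_j(\tau)$ is absolutely continuous.

By \eqref{speed}, $a_3/t$ converges almost everywhere. So for large $\Lambda$, the set $\{|a_3|>\Lambda t\}\cap B'$ has small measure, uniformly for small $t$. We can therefore fix $\Lambda$ so that, for every $p\in B$, all the points $p\,g_j(\tau)$ avoid this set with probability at least $1/2$. Hence $|a_3(p)|\le C\Lambda t+2\,\mathbb E[e_\tau(p)]$ almost everywhere. Integrating and adding \eqref{c4}, we conclude that
$$I(B)\le Ct+Ct^{\gamma/2}I(B').$$
Apply this along a chain of more than $2/\gamma$ nested balls in $B_0$. Since $I(B_0)$ is bounded, we get $I(B)\le Ct$ for every ball $B\Subset B_0$ concentric with $B_0$.

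\emph{Step 5. Conclusion.}
We now know that $e_\tau/t\to0$ in $L^1(B)$. Divide \eqref{c5} by $t$, take $\phi=\phi_t$, and let $t\downarrow0$. By \eqref{speed}, $\zeta(u)(p)\le\zeta(u)(p\exp\tau Y)$ for almost every $p\in B$. Replacing $Z$ by $-Z$ gives the opposite inequality. So $Y(\arctan\zeta(u))=0$ on $U'$, and Lemma \ref{lines} applies.
\end{proof}

\begin{thebibliography}{KMX3}
\bibitem[Aus]{Aus} A.~Austin, \emph{The contact mappings of a flat $(2,3,5)$-distribution}, Ann. Global Anal. Geom. \textbf{60} (2021).

\bibitem[Bal]{Bal} Z.~Balogh, \emph{Hausdorff dimension distribution of quasiconformal mappings on the Heisenberg group}, J. Anal. Math. \textbf{83} (2001).

\bibitem[BH]{BH} R.~Bryant and L.~Hsu, \emph{Rigidity of integral curves of rank 2 distributions}, Invent. Math. \textbf{114} (1993).

\bibitem[CC]{CC} L.~Capogna and M.~Cowling, \emph{Conformality and $Q$-harmonicity in Carnot groups}, Duke Math. J. \textbf{135} (2006).

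\bibitem[CP]{CP} M.~Carrasco Piaggio, \emph{Orlicz spaces and the large scale geometry of Heintze groups}, Math. Ann. \textbf{368} (2017).

\bibitem[Cor]{Cor} Y.~Cornulier, \emph{On the quasi-isometric classification of locally compact groups}, arXiv:1212.2229.

\bibitem[CO]{CO} M.~Cowling and A.~Ottazzi, \emph{Global contact and quasiconformal mappings of Carnot groups}, arXiv:1408.1778.

\bibitem[Dix]{Dix} J.~Dixmier, \emph{Cohomologie des alg\`ebres de Lie nilpotentes}, Acta Sci. Math. (Szeged) \textbf{16} (1955).

\bibitem[Dym]{Dym} T.~Dymarz, \emph{Quasisymmetric maps of boundaries of amenable hyperbolic groups}, arXiv:1404.5099.

\bibitem[FS]{FS} G.~Folland and E.~Stein, \emph{Hardy spaces on homogeneous groups}, Princeton University Press, 1982.

\bibitem[HK]{HK} J.~Heinonen and P.~Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. \textbf{181} (1998).

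\bibitem[Kac]{Kac} V.~Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[KMX1]{KMX1} B.~Kleiner, S.~M\"uller and X.~Xie, \emph{Pansu pullback and rigidity of mappings between Carnot groups}, arXiv:2004.09271.

\bibitem[KMX2]{KMX2} B.~Kleiner, S.~M\"uller and X.~Xie, \emph{Sobolev mappings between nonrigid Carnot groups}, arXiv:2112.01866.

\bibitem[KMX3]{KMX3} B.~Kleiner, S.~M\"uller and X.~Xie, \emph{Rigidity of flag manifolds}, arXiv:2201.01648.

\bibitem[LX]{LX} E.~Le Donne and X.~Xie, \emph{Rigidity of fiber-preserving quasisymmetric maps}, arXiv:1501.02391.

\bibitem[Lel]{Lel} J.~Lelmi, \emph{On the smoothness of $C^1$-contact maps between Carnot groups in the rigid case}, preprint, 2020.

\bibitem[OW]{OW} A.~Ottazzi and B.~Warhurst, \emph{Contact and 1-quasiconformal maps on Carnot groups}, arXiv:1001.3817.

\bibitem[Pan]{Pan} P.~Pansu, \emph{M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. (2) \textbf{129} (1989).

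\bibitem[Rum]{Rum} M.~Rumin, \emph{Differential geometry on C-C spaces and application to the Novikov--Shubin numbers of nilpotent Lie groups}, C. R. Acad. Sci. Paris S\'er. I \textbf{329} (1999).

\bibitem[San]{San} L.~J.~Santharoubane, \emph{Kac--Moody Lie algebras and the classification of nilpotent Lie algebras of maximal rank}, Canad. J. Math. \textbf{34} (1982).
\end{thebibliography}
\end{document}
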